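\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{cor}[theo]{Corollary}
\newtheorem{lemma}[theo]{Lemma}
\newcommand{\Q}{\mathbb Q}\newcommand{\Z}{\mathbb Z}\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}\newcommand{\T}{\mathbb T}\newcommand{\PP}{\mathbb P}
\newcommand{\cO}{\mathcal O}\newcommand{\cL}{\mathcal L}\newcommand{\cM}{\mathcal M}
\newcommand{\cW}{\mathcal W}\newcommand{\cT}{\mathcal T}\newcommand{\cE}{\mathcal E}
\newcommand{\ga}{\mathfrak a}\newcommand{\gb}{\mathfrak b}\newcommand{\gm}{\mathfrak m}
\newcommand{\gn}{\mathfrak n}\newcommand{\go}{\mathfrak o}\newcommand{\gp}{\mathfrak p}
\newcommand{\gq}{\mathfrak q}\newcommand{\gr}{\mathfrak r}\newcommand{\gs}{\mathfrak s}
\newcommand{\gu}{\mathfrak u}\newcommand{\gk}{\mathfrak k}\newcommand{\gi}{\mathfrak i}
\newcommand{\gM}{\mathfrak M}\newcommand{\rb}{\overline\rho}
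\newcommand{\hot}{\mathbin{\widehat\otimes}}
\DeclareMathOperator{\GL}{GL}\DeclareMathOperator{\SL}{SL}\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\Sym}{Sym}\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Spec}{Spec}\DeclareMathOperator{\Ad}{Ad}\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\rH}{H}

\begin{document}

\title[Multiplicities modulo $p$ for Hilbert modular varieties]
{Multiplicities modulo $p$ in the cohomology of Hilbert modular varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $p\geq5$ be unramified in a totally real field. We compute the multiplicity of a system of Hecke eigenvalues in the mod $p$ cohomology of the Hilbert modular variety, and the Cohen--Macaulay type of the local Hecke algebra. The result holds in every level prime to $p$ and every weight $2\leq k_\tau\leq p+1$, under a mild condition on the Galois image. Both numbers are given by explicit local factors at $p$. This extends Dimitrov's theorem on freeness and the Gorenstein property, and determines exactly where in this range its conclusions fail.
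\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section*{Introduction}

We work over a totally real field $F$, with $[F:\Q]=d$, integers $\go$ and Galois closure $\widetilde F$. A level $\gn\subset\go$ and a prime $p$ are given, subject to

\medskip
{\bf (I)} $p\geq5$, and $p$ is unramified in $F$ and prime to $\gn$.

\medskip
The set $J_F$ of embeddings $F\to\overline\Q_p$ is the union of the sets $J_\gp=\Hom(F_\gp,\overline\Q_p)$, $\gp\mid p$. Let $\cO$ be the ring of integers of a large $p$-adic field, with residue field $\kappa$. We consider the weights

\medskip
{\bf (II$'$)} $2\leq k_\tau\leq p+1$ for all $\tau\in J_F$,

\medskip\noindent
and the representations $V=\bigotimes_\tau\Sym^{k_\tau-2}\cO^2\otimes(\lambda\circ\det)$ of $\GL_2(\go_p)$. Here $\lambda$ is a continuous character of $\go_p^\times$ such that the global units $\equiv1\pmod\gn$ act trivially on $V$. The range {\bf (II$'$)} is the one in which $V\otimes\kappa$ is irreducible. If the $k_\tau$ have the same parity, the usual algebraic local systems are of this form, but we impose no parity condition.

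Let $Y$ be the Hilbert modular variety of level $K_1(\gn)$, viewed as an orbifold. Let $\T$ be the full Hecke algebra of $\rH^\bullet(Y,V)$. It is generated over $\cO$ by $T_v,S_v$ for $v\nmid\gn p$, by $U_v$ for $v\mid\gn$, and by the optimally normalized $T_\gp$ for $\gp\mid p$ (written $T_{0,\gp}$ in \cite{Di1}). Let $\gm$ be a maximal ideal with residue field $\kappa$ and Galois representation $\rb:G_F\to\GL_2(\kappa)$. With $\omega$ the mod $p$ cyclotomic character, we assume

\medskip
{\bf (Im)} $\rb|_{G_{F(\zeta_p)}}$ is absolutely irreducible, and there is $g\in G_{\widetilde F}$ such that, for every $G_\Q$-conjugate $g'$ of $g$, the ratio of the eigenvalues of $\rb(g')$ is different from $\omega(g)^{\pm1}$.

\medskip
This holds for every irreducible $\rb$ whose projective image is not dihedral (and not $S_4$, if $p=5$). For $p>8d$ the second clause follows from the first (Lemma \ref{image}).

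\subsection{The local factors.}
Fix $\gp\mid p$, and let $\mathrm{Fr}$ be the arithmetic Frobenius of $F_\gp$. For an eigenform $f$ belonging to $\gm$, a twist of $\rho_f|_{G_{F_\gp}}$ is crystalline with Hodge--Tate weights $\{0,k_\tau-1\}$. Let $\gM=\bigoplus_{\tau\in J_\gp}\gM_\tau$ be the reduction of its Breuil--Kisin module. Each $\gM_\tau$ is free of rank two over $\kappa[[u]]$, and $\varphi$ maps $\gM_{\tau\circ\mathrm{Fr}}$ to $\gM_\tau$.

We call \emph{chain} a subset $C\subset J_\gp$ of one of the following two kinds.
\begin{enumerate}
\item $C=\{\tau_1,\dots,\tau_{a+2}\}$, where $a\geq0$, $\tau_{j-1}=\tau_j\circ\mathrm{Fr}$, and the weights are successively $2,p,\dots,p,p+1$. It is \emph{active} if the matrix of $\varphi^{a+2}:\gM_{\tau_0}\to\gM_{\tau_{a+2}}$ is a power of $u$ times an invertible matrix.
\item $C=J_\gp$, if $k_\tau=p$ for all $\tau\in J_\gp$. It is \emph{active} if $\rb(G_{F_\gp})$ consists of scalars.
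\end{enumerate}
In both cases put $a(C)=\#\{\tau\in C: k_\tau=p\}$. Activity does not depend on $f$ (Lemma \ref{lattices}). For instance, suppose that $\gM$ is a sum of two modules of rank one, and that $\varphi$ is invertible on the first exactly at the $\tau\in J$. Then a chain of the first kind is active if and only if $C\cap J$ or $C\setminus J$ equals $\{\tau_1\}$.

\subsection{Arithmetic results.}${}$

\medskip\noindent
{\bf Main Theorem.} {\it Assume {\bf (I)}, {\bf (II$'$)} and {\bf (Im)}, and let $C$ run over the active chains.

{\rm(i)} $\dim_\kappa\rH^\bullet(Y,V\otimes\kappa)[\gm]=2^d\prod_C\bigl(a(C)+1\bigr)$.

{\rm(ii)} The $2^d$ eigenspaces of the Weyl group $\{\pm1\}^d$ in $\rH^\bullet(Y,V)_\gm=\rH^d(Y,V)_\gm$ are indecomposable $\T_\gm$-modules, all isomorphic.

{\rm(iii)} The Cohen--Macaulay type of $\T_\gm$ is $\prod_C\bigl(2a(C)+1\bigr)$.}

\begin{cor}\label{equiv}
Under these hypotheses the following are equivalent: the dimension in {\rm(i)} is $2^d$; $\rH^d(Y,V)_\gm$ is free of rank $2^d$ over $\T_\gm$; $\T_\gm$ is Gorenstein; no active chain contains a $\tau$ with $k_\tau=p$.
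\end{cor}

In \cite{Di1} the order of the cohomological congruence module of a newform $f$ is expressed through $L(\Ad^0f,1)$, and freeness gives a converse to the congruence criterion (Theorem A there). This converse survives the failure of freeness.

\begin{cor}\label{congr}
Under the same hypotheses, let $f$ be a newform of level $\gn$ belonging to $\gm$, with coefficients in $\cO$. Its congruence module in any eigenspace of the Weyl group is non-zero if and only if $\T_\gm\neq\cO$.
\end{cor}

\subsection{Explicit results.}
A chain of the first kind with $a>0$ contains weights of both parities. Hence:

\begin{cor}
Assume in addition that the $k_\tau$ have the same parity. Let $\mathcal P$ be the set of $\gp\mid p$ such that $k_\tau=p$ for all $\tau\in J_\gp$ and $\rb|_{G_{F_\gp}}$ is scalar. Then the multiplicity and the type are
$$2^d\prod_{\gp\in\mathcal P}\bigl([F_\gp:\Q_p]+1\bigr)\qquad\text{and}\qquad\prod_{\gp\in\mathcal P}\bigl(2[F_\gp:\Q_p]+1\bigr).$$
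In particular, freeness and the Gorenstein property hold in all even weights $\leq p+1$.
\end{cor}

The exceptional factors do occur. Take an icosahedral newform of weight one over $\Q$, an abelian $F$, and a large prime $p$ which splits in the icosahedral field. Multiply the form by $E_{p-1}$, lift it to an eigenform of weight $p$, and base change to $F$. Then $\mathcal P$ contains every $\gp\mid p$. If $F$ is quadratic and $p$ is inert, the multiplicity is $12$ and the type is $5$.

\subsection{Earlier work.}
Dimitrov \cite[Theorem B]{Di1} proved the first three assertions of Corollary \ref{equiv} when $\sum_\tau(k_\tau-1)<p-1$ and $\mathrm{Ind}_F^\Q\rb$ has large image. His hypotheses imply ours (for $p\geq 5$), and he expected the Gorenstein property to need only a large image for $\rb$ itself. His result generalized those of Mazur \cite{Ma}, Faltings--Jordan \cite{FJ} and Diamond \cite{D2}, and was refined under similar hypotheses in \cite{Di2}. Caraiani and Tamiozzo \cite{CT} have since proved the vanishing outside degree $d$ in all weights. We use their theorem, which does not determine multiplicities.

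For $F=\Q$ and $k\leq p+1$, multiplicity one outside the scalar case is in Edixhoven \cite{Ed}. Wiese \cite{Wi} showed that it fails in the scalar case, and Calegari--Geraghty \cite{CG} that the multiplicity is then two in minimal level. The weights containing a chain are known from the study of the singular components of the Emerton--Gee stack \cite{GKKSW,KS}; Kansal and Savoie determine which of these have Gorenstein normalization. Section \ref{local} is an integral counterpart of their work, based on \cite{Ki2,GLS,Ba}.

We replace Fontaine--Laffaille theory and the $q$-expansion principle by patching. Its use for freeness goes back to Diamond \cite{D1} and Fujiwara; for the numerical argument of \S\ref{whit} see also \cite{IKM}. The idea of identifying a patched module by self-duality in a class group is Manning's \cite{Mn}. Section \ref{ihara} extends to dimension $d$ the method of Manning--Shotton \cite{MS}, itself based on Taylor's change of types. Our use of Whittaker vectors follows Emerton--Helm \cite{EH}.

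We do not know whether the theorem holds for every irreducible $\rb$. The first clause of {\bf (Im)} is needed for patching. The second is used only to apply \cite{CT}.

\section{Cohomology of Hilbert modular varieties.}

Put $\F=\overline\F_p$ and $W=W(\F)$. The theorem can be checked after an unramified extension of scalars. Objects are constructed over finite residue fields and then extended to $W$ without comment. We write MCM for maximal Cohen--Macaulay, $\epsilon$ for the cyclotomic character (of Hodge--Tate weight $-1$), and $S$ for the set of primes dividing $\gn$.

\subsection{Vanishing and central characters.}

\begin{lemma}\label{image}
Let $\rb$ be absolutely irreducible. Then {\bf (Im)} holds if its projective image is not dihedral, and not $S_4$ when $p=5$. The second clause of {\bf (Im)} holds if $p>8d$.
\end{lemma}

\begin{proof}
If $\rb$ is not dihedral, it remains irreducible over the cyclic extension $F(\zeta_p)$. For non-solvable image the second clause is proved in \cite[\S7.1]{CT}. For $A_4$ and $S_4$, take $g$ with $\omega(g)$ of order $p-1$, which {\bf (I)} allows.

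In the dihedral case let $G'\subset G_{\widetilde F}$ be the common kernel of the conjugates of the quadratic character. On $G'$ the ratios of eigenvalues are $d$ characters $\theta_\tau$, and $\omega^2$ has order at least $(p-1)/4\geq2d$. The characters $\theta_\tau\omega$ and $\theta_\tau^{-1}\omega$ are conjugate and have product $\omega^2$, so both have order at least $2d$. The kernels of these $2d$ characters cannot cover $G'$.
\end{proof}

Theorem B of \cite{CT} contains the following statement. Let $K$ be neat, and hyperspecial at a prime $\ell\nmid2p$ split in $F$. Suppose that $\rb$ is absolutely irreducible and that no $\rb(\mathrm{Frob}_v)$, $v\mid\ell$, has eigenvalues in the ratio $\ell^{\pm1}$. Then $\rH^i_c(Y_K,\F_p)_{\rb}=\rH^i(Y_K,\F_p)_{\rb}$, and this vanishes for $i\neq d$. By {\bf (Im)} and Chebotarev it applies to every neat $K$.

Since $\zeta_p+\zeta_p^{-1}\notin F$, no inner form of $\PGL_2$ over $F$ has a rational element of order $p$. By Hochschild--Serre and Poincar\'e duality, the vanishing extends to all levels and coefficients, and to the quotients of the $Y_K$ by the centre.

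Let $\psi$ be the Teichm\"uller lift of the central character of $\gm$. Let $V'$ be a representation of $K_p=\GL_2(\go_p)$ on a finitely generated $W$-module, with central character compatible with $\psi$. Denote by $H(K,V')$ the localization at $\rb$ of $\rH^d(Y_K/\mathbb A_{F,f}^\times,\,\cdot\,)$ with coefficients in the local system defined by $V'$ and $\psi$. By the vanishing, it is exact in $V'$. If $V'$ is free, it is free over the group ring of any $p$-group of deck transformations, and the invariants are the cohomology of the quotient.

The centre acts on $\rH^d(Y,V)_{\rb}\otimes W$ through a local Gorenstein ring $\Lambda$, finite and free over $W$. It is a group ring of the $p$-part of the ray class group modulo $\gn$. Write the tautological id\`ele class character as $\psi\xi^2$, with $\xi\equiv1$. Shapiro's lemma and twisting by $\xi^{-1}\circ\det$ give
\begin{equation}\label{shapiro}
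\rH^d(Y,V)_{\rb}\otimes W=\Bigl(\varinjlim_{K_S}H(K_SK^S,V_0)\otimes_W\Lambda(\xi\circ\det)\Bigr)^{K_1(\gn)}.
\end{equation}
Here $V_0$ is a twist of $V$ with Teichm\"uller central character, so it is defined over $W$. By {\bf (II$'$)} it is self-dual up to twist.

\subsection{Galois representations.}
Let $\widetilde\tau$ run over representatives of $G_\Q/G_F$. We fix $\C_p\cong\C$.

\begin{prop}\label{classical}
{\rm(i)} The space $\varinjlim_{K^p}H(K,V_0)\otimes\C$ is the sum, over distinct lifts $\rho$ of $\rb$ of determinant $\psi\epsilon^{-1}$, of $2^d$ copies of the generic representation $\bigotimes'_{v\nmid p}\pi(\rho_v)$. After a twist depending only on $V_0$, each $\rho_\gp$ is crystalline of weights $\{0,k_\tau-1\}$, and $T_\gp$ acts by the trace of $\varphi^{[F_\gp:\Q_p]}$.

{\rm(ii)} For $g\in G_{\widetilde F}$ let $\vartheta(g)$ be the Hecke operator $\prod_\tau\tr\rho(\widetilde\tau^{-1}g\widetilde\tau)$. Given $g_1,\dots,g_{4^d}\in G_{\widetilde F}$, put $D=\det(\vartheta(g_ig_j))$. Let $D_j(g)$ be this determinant with its $j$-th column replaced by $(\vartheta(g_ig))_i$. Then $D\cdot\bigl(Dg-\sum_jD_j(g)g_j\bigr)=0$ on $H(K,V_0)$.
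\end{prop}

\begin{proof}
Modulo $p^n$, $H(K,V_0)$ embeds equivariantly in a sum of copies of the cohomology in weight two at a deeper level at $p$, which is torsion free. This gives the representations $\rho$, and reduces (ii) to an eigenform of weight two. If $D\neq0$ at this form, the $g_j$ give a basis of the endomorphisms of the tensor induction of $\rho$. This representation is then irreducible, so it is the multiplicity space, which has the same semisimplification on $G_{\widetilde F}$ by \cite{BL}. Cramer's rule gives (ii).

Assertion (i) is classical if the $k_\tau$ have the same parity. In general put $n_\tau=k_\tau-2$, and extend the character $\lambda$ of $V_0$ to $F_p^\times$. As a representation of $\GL_2(F)$, $V_0\otimes\C$ is the twist of $\bigotimes\Sym^{n_\tau}|\det|^{-n_\tau/2}$ by the character $\lambda(x)\prod|\tau x|^{n_\tau/2}$. This has finite order on $\go^\times$. By Chevalley's theorem it extends to a smooth character $\chi_1$ of $\mathbb A_{F,f}^\times$, unramified at $p$. The Eichler--Shimura--Harder isomorphism gives the decomposition, with summands the twists by $\chi_1$ of cuspidal representations $\pi$ of weight $k$.

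Let $F'/F$ be a general CM quadratic extension, split above $p$ and at a given $v$. Let $\chi_2$ be a Hecke character of $F'$, unramified at $p$, of infinity type $\prod(z_\tau/|z_\tau|)^{n_\tau}$. Then $\pi_{F'}\otimes\chi_2$ is regular algebraic and polarizable. On $F'^\times$, the ratio of $\chi_1\circ\mathrm N$ and $\chi_2$ is $\lambda\circ\mathrm N$ times an algebraic character, so it defines a $p$-adic character of $G_{F'}$. Up to this twist, $\rho|_{G_{F'}}$ is attached to $\pi_{F'}\otimes\chi_2$. The local assertions follow from local-global compatibility for the latter \cite[Theorem 2.1.1]{BLGGT}.
\end{proof}

\subsection{Monodromy in Iwahori level.}
Let $\ell\neq p$ be split in $F$. In a decomposition group at $\ell$, choose an arithmetic Frobenius $\phi$ and a lift $s$ of a generator of tame inertia.

\begin{prop}\label{monodromy}
Let $K_\ell$ be Iwahori, let $w\nmid p\ell$, and put $H=\varinjlim_{K_w}H(K,V_0)$. There is a constant $c$, independent of $K$, such that $\mathcal N=(s-1)^d/d!$ maps $H$ to $H[\phi^2-c]$. The map $\mathcal N:H\to H[\phi^2-c]$ induces zero on $\SL_2(F_w)$-coinvariants.
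\end{prop}

\begin{proof}
We use the following facts on the model of $Y_K$ over $\Z_\ell$, for $K$ small \cite{TX,DKS}. \'Etale locally it is a product of $d$ curves, each smooth or of equation $xy=\ell$, with canonically labelled branches. The points at which all $d$ factors are singular are the superspecial points. They form, Hecke equivariantly, the Shimura set of the quaternion algebra ramified at all places above $\ell\infty$, and $\phi^2$ acts on them as a fixed central element. Moreover the nearby cycles $R\Psi$ compute the cohomology of the generic fibre \cite{LS}.

Locally $R\Psi$ is an exterior tensor product \cite[\S4]{Il}, and $s=\bigotimes s_i$. By the Picard--Lefschetz formula, $(s_i-1)^2=0$ and $s_i-1$ factors through the skyscraper sheaf of rank one at the node. So $(s-1)^d=d!\prod(s_i-1)$ is $d!$ times a map which factors through the superspecial points.

Take cohomology, localize, and pass to the invariants under the level group and the centre. We find that $\mathcal N$ factors as $H\to\mathcal S\to H$, where $\mathcal S$ is a space of automorphic forms on the definite algebra, localized at $\rb$. On the image of $\mathcal S$, $\phi^2$ is a constant $c$. Finally, the coinvariants of $\mathcal S/p$ are dual to a space of $\SL_2(F_w)$-invariant forms mod $p$. Such forms are Eisenstein by strong approximation, so $\mathcal S$ has no coinvariants.
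\end{proof}

\subsection{Whittaker vectors.}
Let $v\nmid p$, with uniformizer $\varpi$ and norm $q$. Fix an additive character of $F_v$ of conductor $\go_v$. Applied to the upper right entry, it defines a character of the group $\left(\begin{smallmatrix}1+\varpi\go_v&\varpi^{-1}\go_v\\0&1\end{smallmatrix}\right)$, whose pro-order is prime to $p$. Let $e_v$ be the associated idempotent.

For a smooth $W[\GL_2(F_v)]$-module $X$, the module $e_vX$ maps isomorphically onto the Whittaker coinvariants. The same holds if the character is twisted on $1+\varpi\go_v$. Moreover $e_vX=0$ if and only if $\SL_2(F_v)$ acts trivially (see \cite[\S3]{EH}). Put $e=\prod_{v\in S}e_v$ and $G_S=\prod_{v\in S}\GL_2(F_v)$.

\begin{lemma}\label{kirillov}
Let $X$ be a smooth $W[G_S]$-module.

{\rm(i)} If $X$ has no $\SL_2(F_v)$-invariants for any $v\in S$, then $eX'\neq0$ for every submodule $X'\neq0$.

{\rm(ii)} If $X$ has no $\SL_2(F_v)$-coinvariants for any $v\in S$, then $eX$ generates $X$. Its image generates $X_{K_1(\gn)}$ under the transposes of the $U_v$.
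\end{lemma}

\begin{proof}
We may treat one place at a time, and only the last assertion needs proof. Let $\mu:X\to W[1/p]/W$ be $K_1(\gn)$-invariant, and suppose that all the $U_v^j\mu$ vanish on $e_vX$. Let $n_j$ be the average over $\left(\begin{smallmatrix}1&\varpi^{-j}\go_v\\0&1\end{smallmatrix}\right)$. Summing over the conjugates of $e_v$ by $\mathrm{diag}(\go_v^\times,1)$ gives $(n_0-n_1)U_v^j\mu=0$. As $U_v^j=q^j\mathrm{diag}(\varpi^j,1)n_j$, this says that $n_j\mu=n_{j+1}\mu$. So $\mu$ is fixed by all upper unipotent matrices and by $K_1(\gn)$, hence by $\SL_2(F_v)$. Thus $\mu=0$.
\end{proof}

\section{Crystalline deformation rings in weights at most $p+1$.}\label{local}

Fix $\gp\mid p$ and put $h=[F_\gp:\Q_p]$. Number $J_\gp$ by $i\in\Z/h$, with $\tau_{i-1}=\tau_i\circ\mathrm{Fr}$, and put $r_i=k_{\tau_i}-1$. In this section $\rb$ is the local representation, twisted as in Proposition \ref{classical}.

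Let $R_\gp$ be the reduced flat ring of its framed crystalline lifts with weights $\{0,r_i\}$ and fixed determinant. It has relative dimension $h+3$ and regular generic fibre \cite{Ki2}. Let $t\in R_\gp[1/p]$ be the trace of $\varphi^h$. Let $C_1,\dots,C_m$ be the active chains in $J_\gp$, and put $a=(a(C_j))_j$ and $Z=(\PP^1)^m$.

\begin{theo}\label{localthm}
The ring $R_\gp[t]$ is finite over $R_\gp$. Distinct local factors define closed subsets of $\Spec R_\gp/p$ with no common component. Let $A_\gp$ be one of these factors.

{\rm(i)} $A_\gp$ is a normal Cohen--Macaulay domain and $A_\gp/p$ is reduced.

{\rm(ii)} There is a projective morphism $\cL\to\Spec A_\gp$ with reduced closed fibre $Z$, which is an isomorphism after inverting $p$ and contracts no divisor. Either $\cL$ is formally smooth over $W$ at its closed points, or $\cL=\Spec A_\gp$ is formally smooth over a completion of $W[x_1,x_2,x_3]/(x_1x_2-px_3)$.

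{\rm(iii)} There is an MCM module $N_\gp$ of rank one with a perfect pairing $N_\gp\otimes N_\gp\to\omega_{A_\gp}$. Modulo the maximal ideal, this pairing is the multiplication $\rH^0(Z,\cO(a))^{\otimes2}\to\rH^0(Z,\cO(2a))$. The module $N_\gp$ is free at all primes of $A_\gp/p$ of height at most two.
\end{theo}

\subsection{Lattices.}
Let $G_\infty$ be the Galois group of $F_\gp(p^{1/p^\infty})$, and $\cE=\bigoplus\cE_i$ the \'etale $\varphi$-module of $\rb|_{G_\infty}$. The $\cE_i$ are planes over $\F((u))$, and $\varphi:\cE_{i-1}\to\cE_i$ is semilinear for $u\mapsto u^p$.

A lattice $\gM=(\gM_i)$ in $\cE$, or in a deformation of $\cE$ to an Artinian $\F$-algebra, is \emph{of type $r$} if each $\gM_{i-1}$ has a basis $e_1,e_2$ such that
$$f_1=u^{-r_i}\varphi(e_1),\qquad f_2=\varphi(e_2)$$
is a basis of $\gM_i$. Since $r_i\leq p$, such \emph{adapted} bases are exactly those for which $e_1$ spans a certain line $P_{i-1}\subset\gM_{i-1}/u$. Let $P_i'\subset\gM_i/u$ be the line spanned by $f_2$. If $r_i<p$, let $P_i''$ be the line spanned by $f_1$.

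Number a chain of the first kind as $1,\dots,b+2$, and consider the condition
\begin{equation}\label{lines}
P_1=P_1',\qquad P_j=P_j''\quad(2\leq j\leq b+1).
\end{equation}
If it holds and $e_1,e_2$ is an adapted basis of $\gM_0$, induction gives
\begin{equation}\label{family}
\begin{aligned}
\gM_j&=u^{1-p^{j-1}}\langle u^{-1}\varphi^je_1,\ \varphi^je_2\rangle\qquad(1\leq j\leq b+1),\\
\gM_{b+2}&=u^{-p^{b+1}}\langle\varphi^{b+2}e_1,\ \varphi^{b+2}e_2\rangle.
\end{aligned}
\end{equation}
So the chain is active for $\gM$. Conversely, if it is active, then \eqref{family} defines a lattice of type $r$ for every line $P_0\subset\gM_0/u$. Only $\gM_1,\dots,\gM_{b+1}$ move in this family. No chain moves $\gM_0$ or $\gM_{b+2}$, so the families for different chains are independent.

We say that we are in the \emph{unramified case} if all $r_i=p-1$ and $\rb$ is a twist of an unramified representation. We then denote the Frobenius of the latter by $\Phi$.

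\begin{lemma}\label{lattices}
Suppose that $\cE$ has a lattice of type $r$. In the unramified case these lattices correspond to the eigenlines of $\Phi$. Otherwise they all have the same active chains and form the family $Z$ given by \eqref{family}; if moreover all $r_i=p-1$, then $P_i\neq P_i''$ for some $i$.
\end{lemma}

\begin{proof}
As in \cite{PR}, $\varphi$ embeds the Bruhat--Tits tree of $\cE_{i-1}$ in that of $\cE_i$, multiplying distances by $p$. Let $x_i$ be the vertex of $\gM_i$. Type $r$ means that $x_i$ is the image of the point at distance $r_i/p$ from $x_{i-1}$ in the direction $P_{i-1}$.

The type determines $\det\gM_i$. So the distances $d_i$ between two lattices of type $r$ are even, and vanish only where the lattices agree. From $d_i\geq pd_{i-1}-2p$ we get $d_i\in\{0,2\}$. If $d_{i-1}=0$ and $d_i=2$, then $r_i=1$ and the midpoint is $\varphi(x_{i-1})$, in the direction $P_i'$. If $d_{i-1}=2$, both lines $P_{i-1}$ point to the midpoint, and $d_i=2(p-r_i)$. When $r_i=p-1$, the new midpoint is the image of the old one, in the direction $P_i''$. Thus either the two lattices differ along chains satisfying \eqref{lines}, or all $r_i=p-1$ and the midpoints satisfy $m_i=\varphi(m_{i-1})$.

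Let all $r_i=p-1$. Vertices with $m_i=\varphi(m_{i-1})$ exist exactly when $\rb|_{G_\infty}$ is projectively unramified. This is the unramified case, since the inertia of $G_\infty$ normally generates the inertia of $G_{F_\gp}$. If $P_i=P_i''$ for all $i$, the neighbours of the $x_i$ in these directions are such vertices. Finally, given such $m_i$, the distances $d_i'$ from $x_i$ to $m_i$ satisfy $d_i'=|pd_{i-1}'\pm(p-1)|$. Hence they equal $1$, and the $x_i$ correspond to a $\varphi$-stable system of directions at the $m_i$.
\end{proof}

\subsection{Tangent spaces.}
For a lattice $z=\gM$ of type $r$, let $\mathcal F_z$ be the following functor on Artinian $\F$-algebras. It classifies framed deformations of $\rb|_{G_\infty}$ with fixed determinant, together with a lattice of type $r$ lifting $z$. The trace of $\varphi^h$ on $\gM_0/u$ is a function $t$ on it. Its tangent space $T_z$ maps to the space of cocycles $\mathbf Z=Z^1(G_\infty,\Ad^0\rb)$. For a line in $\F^2$, let $\gu\subset\gb\subset\gs=\mathfrak{sl}_2$ denote the associated nilpotent line and Borel subalgebra.

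\begin{lemma}\label{tangent}
We have $\dim T_z=h+3$.

{\rm(i)} Outside the unramified case, $\mathbf Z$ has a subspace $\mathbf Z_0\oplus\bigoplus_j\gs^{a_j+1}$, independent of $z$, such that $T_z\to\mathbf Z$ has image $\mathbf Z_0\oplus\bigoplus_j\gu_j^{a_j+1}$ and kernel of dimension $m$. Here $\gu_j$ is attached to the $j$-th coordinate of $z\in Z$.

{\rm(ii)} In the unramified case with $\Phi$ scalar, the kernel has dimension one, the image is $\gb\oplus\gu^h\subset\gs^{h+1}\subset\mathbf Z$, and $dt$ is induced by an isomorphism $\gb/\gu\cong\F$.

{\rm(iii)} In the unramified case with $\Phi$ not scalar, $dt$ is injective on the kernel. If there are two lattices, they have different values of $t$, and their tangent spaces embed in $\mathbf Z$ with different images.
\end{lemma}

\begin{proof}
Let $\mathfrak g_i\supset\gk_i$ be the endomorphisms of trace zero of $\cE_i$ and $\gM_i$, and let $\gi_i\subset\gk_i$ be the stabilizer of $P_i$. In the bases $e_1,e_2$ and $f_1,f_2$,
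\begin{equation}\label{adj}
\varphi\begin{pmatrix}\alpha&\beta\\ \gamma&-\alpha\end{pmatrix}=\begin{pmatrix}\varphi\alpha&u^{r_i}\varphi\beta\\ u^{-r_i}\varphi\gamma&-\varphi\alpha\end{pmatrix}.
\end{equation}
Choosing adapted bases, one sees that unframed first order deformations and their automorphisms are $\rH^1$ and $\rH^0$ of the complex
$$K_z=\Bigl[\bigoplus\gi_i\xrightarrow{\varphi-1}\bigoplus\gk_i\Bigr]\ \subset\ K=\Bigl[\bigoplus\mathfrak g_i\xrightarrow{\varphi-1}\bigoplus\mathfrak g_i\Bigr].$$
The map $\varphi-1$ is bijective on $\bigoplus u^2\gk_i$, so $h^1-h^0=h$ for $K_z$, and $\dim T_z=h+3$. The image of $T_z$ in $\mathbf Z$ is the inverse image of the image of $\rH^1(K_z)$ in $\rH^1(K)$. The kernel has dimension $h^0(K/K_z)$.

(i) Along an active chain $1,\dots,b+2$, use $\varphi^j$ of a fixed basis of $\gM_0$ to identify $\mathfrak g_j$ with $\gs((u))$. By \eqref{family}, $\gi_j=\gb+u\gs[[u]]$ for $0\leq j\leq b+1$, $\gk_j=\gi_j+u^{-1}\gu$ for $1\leq j\leq b+1$, and $\gk_{b+2}=\gs[[u]]$. Define complexes $K'\subset K_z^+\subset K''$ by modifying $K_z$ along every active chain. In all three, replace $\gi_0,\dots,\gi_{b+1}$ by $\gs[[u]]$. Replace $\gk_1,\dots,\gk_{b+1}$ by $\gs[[u]]$, by $\gs[[u]]+u^{-1}\gu$ and by $u^{-1}\gs[[u]]$ respectively.

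Then $K'$ and $K''$ do not depend on $z$. Each chain contributes to $K_z^+/K_z$ a surjection $(\gs/\gb)^{b+2}\to(\gs/\gb)^{b+1}$. It contributes $\gu^{b+1}$ to $K_z^+/K'$ and $\gs^{b+1}$ to $K''/K'$, both in degree one. So it suffices to prove that $\rH^0(K/K'')=0$.

Let $(\eta_i)$ represent a class, and let $n_i\geq0$ be the order of the pole of $\eta_i$. We measure it against $\gs[[u]]$ along active chains and against $\gk_i$ elsewhere. Then $p(n_{i-1}-1)\leq\max(n_i,1)$, so all $n_i\leq1$. Along an active chain $\varphi$ multiplies pole orders by $p$, so $n_0=\dots=n_{b+2}=0$.

At the other indices, $\varphi(\eta_{i-1})$ and $\eta_i$ have the same polar part, and we apply \eqref{adj}. If $n_{i-1}=0$ and $\eta_{i-1}\notin\gi_{i-1}$, then $r_i=n_i=1$ and the residue of $\eta_i$ has image $P_i'$. If $n_{i-1}=1$, then the residue of $\eta_{i-1}$ has image $P_{i-1}$ and $n_i=p-r_i$; when $n_i=1$, the residue of $\eta_i$ has image $P_i''$. A maximal run of poles would therefore give a further chain satisfying \eqref{lines}, or else $r_i=p-1$ and $P_i=P_i''$ for all $i$. Both are impossible, so the class is zero.

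(ii), (iii) Using the vertices $m_i$, identify all $\mathfrak g_i$ with $\gs((u))$ so that $\varphi$ has constant matrices. Then $\gi_i=\gb+u\gs[[u]]$ and $\gk_i=\gi_i+u^{-1}\gu$. The map on $\rH^1$ is
$$\gb/(\Ad\Phi-1)\gb\oplus\gu^h\longrightarrow\gs/(\Ad\Phi-1)\gs\oplus\gs^h\subset\rH^1(K).$$
Up to a fixed unit, $t$ is the eigenvalue of $\Phi$ on the line $z$. The classes in $\gu^h$ do not change the action of $\varphi$ on $\gM/u$. If $\Phi$ is not scalar, then $(\Ad\Phi-1)\gb=\gu$ and $\gs^\Phi\subset\gb$. The assertions follow.
\end{proof}

\subsection{Proof of Theorem \ref{localthm}.}
Suppose first that all $r_i=p$ and that $t$ is a unit at some lift. By Lemma \ref{lattices} and the first step below, all lifts have the same $\gM$ modulo the maximal ideal. So $t$ is a unit at every lift, and the lifts are the extensions of $\mu_2\epsilon^{-p}$ by $\mu_1$, with $\mu_1,\mu_2$ unramified. All such extensions are crystalline, the stable line is unique, and $t\in R_\gp$. Thus $R_\gp$ is formally smooth over a completion of the scheme of cocycles for $\epsilon^p\mu$, where $\mu=\mu_1/\mu_2$ is universal over $W[[x_1]]$.

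If $\overline\mu\neq1$, this scheme is smooth. Otherwise, let $\mu$ send Frobenius to $1+x_1$. Then $\rH^2$ is $W[[x_1]]/(p,x_1)$ by local duality. The Galois cohomology is therefore computed by the complex $W[[x_1]]^{h+1}\to W[[x_1]]$ in degrees $1,2$, with matrix $(x_1,-p,0,\dots,0)$. This gives the equation in (ii), and the theorem holds with $\cL=\Spec R_\gp$ and $N_\gp=R_\gp$.

In general, let $\cL$ be the closure of the generic fibre in Kisin's projective $R_\gp$-scheme of Breuil--Kisin lattices; we have $\cL[1/p]=\Spec R_\gp[1/p]$ \cite{Ki2}. The function $t$ extends to $\cL$, so it is integral. We use two facts on the points of $\cL$ over Artinian $\F$-algebras.

First, $\varphi(\gM_{i-1})\not\subset u\gM_i$ at closed points. Indeed, for a crystalline lattice with weights in $[0,p]$, $\varphi$ has elementary divisors $1$ and $(u-p)^{r_i}$ \cite[\S4]{GLS}.

Second, put $\gM_i^\flat=\gM_i\otimes\cO_{\C_p^\flat}$ and $\nu=p/(p-1)$. By the theorem of Gee--Liu--Savitt in the form of \cite[\S\S2.1--2.2]{Ba},
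\begin{equation}\label{galois}
(g-1)\gM_i\subset u^\nu\gM_i^\flat\qquad(g\in G_{F_\gp}).
\end{equation}

\medskip\noindent{\bf These lattices have type $r$.}
The determinant of $\gM$ is constant. By the first fact, $\gM_i$ has a basis $u^{-r_i}(\varphi e_1+\beta\varphi e_2)$, $\varphi e_2$, where $\beta$ is a polynomial of degree $<r_i$. Choose $g$ with $g(u)=\underline\zeta u$, where $\underline\zeta$ generates $\Z_p(1)$; then $\underline\zeta-1$ has order $\nu$. Applying \eqref{galois} to $\gM_i$ and $\gM_{i-1}$, and using $p\nu=p+\nu$, we find that $g(\beta)-\beta$ has order at least $r_i+\nu$. But $(g-1)u^j$ has order $j+\nu$ for $0<j<p$. So $\beta$ is constant.

\medskip\noindent{\bf Uniqueness of the Galois action.}
From now on we exclude the case treated first. Consider two actions of $G_{F_\gp}$ which agree on $G_\infty$ and satisfy \eqref{galois} for one index, say $0$. The difference of the two operators $g$ commutes with $\varphi$. If it is non-zero, let $\nu'\geq\nu$ be its order on $\gM_0$.

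For $n$ divisible by $h$, the span of $\varphi^n(\gM_0)$ lies between $\gM_0$ and $u^b\gM_0$, where $b=\sum_{i=1}^n p^{n-i}r_i\leq(p^n-1)\nu$. Hence $\nu'\geq p^n\nu'-b$, which is absurd if some $r_i<p$. If all $r_i=p$, then $\varphi$ is nilpotent on $\gM/u$. For large $n$ we then get $\nu'\geq p^n\nu'-b+1$, which is again absurd. So the two actions agree.

\medskip\noindent{\bf Smoothness and the closed fibre.}
Put $\overline\cL=\cL\otimes\F$. Its completion at a closed point $z$ is now a subfunctor of the pro-representable functor $\mathcal F_z$. It has dimension $h+3=\dim T_z$. So it is formally smooth and equal to $\mathcal F_z$.

The formal neighbourhood of $z$ in the family \eqref{family} therefore maps to $\cL$. Its Galois action is the constant one, because both satisfy \eqref{galois} on the fixed lattice $\gM_0$. In the scalar case, all lines occur because $\GL_2$ acts by conjugation. So the reduced closed fibre is $Z$, except in the case of two lattices in Lemma \ref{tangent}(iii). There $\cL$ has two components, separated by $t$, and that lemma gives the assertion on distinct factors. We replace $\cL$ by the component corresponding to $A_\gp$.

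\medskip\noindent{\bf Sections.}
Let $\mathcal C$ be the conormal bundle of $Z$ in $\overline\cL$. On $\PP^1$ we have $\gu\cong\cO(-2)$ and $\gb\cong\cO(-1)^2$. By Lemma \ref{tangent}, $\mathcal C$ is the sum of a trivial bundle and of the $\cO_j(2)^{a_j+1}$, or $\mathcal C=\cO(1)^2\oplus\cO(2)^h$ in the scalar case. Hence $\omega_\cL|_Z=\cO(2a)$. We have $\rH^0(\gu^*)=\gs^*$ and $\rH^0(\gb^*)=\gs^*\oplus\F\,dt$. So the same lemma shows that the maximal ideal of $A_\gp$ surjects onto $\rH^0(Z,\mathcal C)$.

For a multidegree $b\geq0$, the bundles $\Sym^n\mathcal C\otimes\cO(b)$ have no higher cohomology. So $\cO(b)$ lifts uniquely to $\cL$ and has no higher cohomology there. By the theorem on formal functions, $\rH^0(\cL,\cO(b))/p=\rH^0(\overline\cL,\cO(b))$ is complete for a filtration with graded module
\begin{equation}\label{graded}
\bigoplus_{n\geq0}\rH^0(Z,\Sym^n\mathcal C\otimes\cO(b)).
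\end{equation}
This is generated in degree zero over $\Sym\rH^0(Z,\mathcal C)$. Consequently $A_\gp=\rH^0(\cL,\cO)$, and the fibre of $\rH^0(\cL,\cO(b))$ at the maximal ideal is $\rH^0(Z,\cO(b))$.

Put $N_\gp=\rH^0(\cL,\cO(a))$. By Grothendieck duality, $A_\gp$ is Cohen--Macaulay with $\omega_{A_\gp}=\rH^0(\cL,\cO(2a))$, and $N_\gp$ is MCM and self-dual. Both $\cL$ and $\overline\cL$ are regular and connected. So $A_\gp$ and $A_\gp/p$ are normal domains, and no divisor is contracted.

Finally, for $b=0$ the spectrum of \eqref{graded} is a product of an affine space and of cones of dimension at least $a_j+2$. For $b=a$ the module \eqref{graded} is invertible, except where a cone with $a_j>0$ is at its vertex. So its first Fitting ideal has height at least three. This ideal is contained in the initial ideal of the first Fitting ideal of $N_\gp/p$, which proves the last assertion. \qed

\begin{cor}\label{class}
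Let $A$ be a power series ring over $\widehat\bigotimes_{\gp\mid p}A_\gp$, and let $N$ be the $A$-module obtained from $\widehat\bigotimes N_\gp$. Every reflexive $A$-module $N'$ of rank one with $N'\cong\Hom(N',\omega_A)$ is isomorphic to $N$.
\end{cor}

\begin{proof}
The ring $A$ is Cohen--Macaulay, with regular generic fibre and reduced special fibre. So it is a normal domain, also after finite extension of scalars. We must show that its class group has no $2$-torsion.

A class of order two gives a non-trivial \'etale double cover outside codimension two. Transfer it to the product of the schemes $\cL$ over $A$. By Theorem \ref{localthm}(ii), this product is a local complete intersection and is regular in codimension two. By purity \cite[X, 3.4]{SGA2} the cover extends to it. It is then trivial by proper base change, since the closed fibre is a product of projective lines.
\end{proof}

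\section{Patching and the Galois action.}\label{patching}

\subsection{The patched module.}
Choose two primes $\ell_1,\ell_2$, prime to $\gn p$, which split completely in the field cut out by $\rb$ over $F(\zeta_p)$. Put $S'=S\cup\{v\mid\ell_1\ell_2\}$. Choose also disjoint finite sets $\Omega_1,\Omega_2$ of places, outside $S'$ and prime to $p$. Each must contain all the places above some prime split in $F$. For every quadratic character $\chi$ with $\rb\cong\rb\otimes\chi$, each must also contain a place with $\chi(v)=-1$.

For $v\in S'$, let $R_v$ be the ring of all framed lifts of $\rb|_{G_{F_v}}$ with determinant $\psi\epsilon^{-1}$. It is a reduced flat complete intersection of relative dimension three \cite[Theorem 2.5]{Sh}. For $v\in\Omega_1\cup\Omega_2$, let $R_v$ be the ring of unramified lifts.

The first clause of {\bf (Im)} and the equality $[F(\zeta_p):F]=p-1$ provide Taylor--Wiles primes \cite[\S3.2]{Ki1}. We apply the usual construction \cite{Ki1,Mn}, in its ultrafilter form \cite[\S\S8--9]{Sc}, to the modules $H(K,V_0)$. It gives the following.
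\begin{enumerate}
\item[(P1)] There is a power series ring $R_\infty$ over the completed tensor product of the $R_\gp$ and the $R_v$. It receives a map from a power series ring $S_\infty$ over $W$, of the same dimension, with augmentation ideal $\ga$.
\item[(P2)] There is a smooth $R_\infty[G_{S'}]$-module $H_\infty$, with commuting actions of the $T_\gp$ and of the abstract group $G_{\widetilde F}$. For $J\subset G_{S'}$ compact open of pro-order prime to $p$, $H_\infty^J$ is finite free over $S_\infty$, and $H_\infty^J/\ga=H(J,V_0)$. It is free over $S_\infty[\Delta]$ for any $p$-group $\Delta\subset\prod\SL_2(\go_v)$ normalizing $J$.
\item[(P3)] $H_\infty$ is $R_\infty[G_{S'}]$-isomorphic to its smooth $S_\infty$-dual, twisted by $\psi\circ\det$. This is Poincar\'e duality, composed with the Atkin--Lehner involutions at the Taylor--Wiles primes.
\item[(P4)] $R_\infty$ acts through a quotient $\mathcal R$ carrying a lift $\rho_\infty:G_F\to\GL_2(\mathcal R)$ of $\rb$, not necessarily continuous. At the chosen places it is conjugate to the universal local lift.
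\end{enumerate}
Elements of $H_\infty^J$ are ultralimits of sequences of classical classes. So any fixed identity between the above operators which holds at all finite levels holds on $H_\infty$. For example, $T_\gp=t$.

\subsection{The factor $2^d$.}
Let $\cT=\bigotimes_\tau\rho_\infty(\widetilde\tau^{-1}\cdot\widetilde\tau)$, a representation of $G_{\widetilde F}$ on $\mathcal R^{2^d}$. In \cite{Di1} the large image hypothesis makes it residually irreducible. Here it is enough that it be irreducible in codimension one, and this is the purpose of $\Omega_1$ and $\Omega_2$.

\begin{prop}\label{tensor}
There is an $\mathcal R[G_{S'}]$-module $\cM$ with $H_\infty=\cT\otimes_{\mathcal R}\cM$, compatibly with all the actions.
\end{prop}

\begin{proof}
Let $\gq\in\Spec\mathcal R$ have height at most one in $R_\infty$. Put $R_j=\widehat\bigotimes_{v\in\Omega_j}R_v$. As $R_\infty$ is flat over $R_1\hot R_2$, we have $\gq\cap R_j\subset(p)$ for at least one $j$. Otherwise $\gq$ would contain a regular sequence of length two. For this $j$, the traces of the $\mathrm{Frob}_v$, $v\in\Omega_j$, are algebraically independent modulo $\gq$.

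Let $\mathcal G\subset\PGL_2^d$ be the Zariski closure of the image of $G_{\widetilde F}$ modulo $\gq$. A Frobenius at the split prime generates a dense subgroup of a maximal torus of $\PGL_2^d$. The representation $\rho_\infty\bmod\gq$ is absolutely irreducible. It is not dihedral: its quadratic character $\chi$ would satisfy $\rb\cong\rb\otimes\chi$, and one of the above traces would vanish. So its projective image is dense in $\PGL_2$, and $\mathcal G$ surjects onto each factor. As $\mathcal G$ contains a maximal torus of each factor, it is all of $\PGL_2^d$. Thus $\cT\bmod\gq$ is absolutely irreducible.

Let $\mathcal U$ be the open set on which $\cT$ is absolutely irreducible. It is covered by the loci $D\neq0$ of Proposition \ref{classical}(ii). By that identity, the action of $\mathcal R[G_{\widetilde F}]$ on $H_\infty$ factors over $\mathcal U$ through $\End(\cT)$. The complement of $\mathcal U$ has codimension at least two, and each $H_\infty^J$ is MCM, so $H_\infty^J=\Gamma(\mathcal U,H_\infty^J)$. Hence the matrix algebra $\End(\cT)$ acts on $H_\infty$, and Morita equivalence gives $\cM$.
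\end{proof}

\section{Ihara's lemma in small codimension.}\label{ihara}

Let $\ell\in\{\ell_1,\ell_2\}$, with places $v_1,\dots,v_d$ above it. The elements $\phi$ and $s$ act on $\cT$ as $\bigotimes\Phi_i$ and $\bigotimes\Sigma_i$. Here $\Phi_i,\Sigma_i$ are the universal matrices at $v_i$. They satisfy $\Phi_i\Sigma_i\Phi_i^{-1}=\Sigma_i^\ell$ and $\det\Phi_i=\ell^{-1}$.

\begin{prop}\label{iharaprop}
Let $\gq\ni p$ be a prime of $R_\infty$ modulo which every $\Sigma_i$ is trivial and every $\Phi_i$ is unipotent and non-trivial. Then $(\cM^{\GL_2(\go_\ell)})_\gq$ has no $\SL_2(F_w)$-coinvariants, for any $w\in S$.
\end{prop}

\begin{proof}
Extend scalars by $\Z_p[\zeta]$, where $\zeta=\zeta_p$, and fix a level away from $\ell$. Let $M^{(0)}$ be the localization at $\gq$ of the Iwahori invariants of $\cM$. For $1\leq j\leq d$ define $M^{(j)}$ likewise, except that the Iwahori subgroup at $v_j$ acts by a character of order $p$ of the ratio of its diagonal entries. These modules are Cohen--Macaulay and $p$-torsion free. By (P2) they have the same reduction $\overline M$ modulo $\zeta-1$. We may assume $\overline M\neq0$.

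\medskip\noindent{\bf Equations.}
Suitably normalized, $U_{v_i}^{\pm1}$ is a root $\alpha_i$ of the characteristic polynomial of $\Phi_i$, and satisfies $(\Sigma_i-\zeta_i^{-1})(\Phi_i-\alpha_i)=0$. Here $\zeta_i=\zeta$ on $M^{(i)}$, for a suitable choice of character, and $\zeta_i=1$ otherwise. These identities hold at finite level by local-global compatibility.

As $\Phi_i$ is not scalar modulo $\gq$, it has a cyclic vector $e_2$. In the basis $e_1=(\Phi_i-\alpha_i)e_2$, $e_2$ we have
$$\Phi_i=\begin{pmatrix}\beta_i&1\\0&\alpha_i\end{pmatrix},\qquad\Sigma_i=\begin{pmatrix}\zeta_i^{-1}&y_i\\0&\zeta_i\end{pmatrix}.$$
If $\zeta_i=1$, the relation between them is $x_iy_i=0$, with $x_i=\beta_i-\ell\alpha_i$. If $\zeta_i=\zeta$, then $\Sigma_i^p=1$, and the relation is $x_iy_i=\zeta^{-1}-\zeta$, with $x_i=\beta_i-\alpha_i$. The operators $x_i,y_i$ on $\overline M$ are the same in both cases.

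\medskip\noindent{\bf Flatness.}
Put $Q_j=\Z_p[\zeta][x_i,y_i]_{i\leq j}/(x_iy_i)$. We show by induction that $\overline M$ is flat over $Q_j/(\zeta-1)$. Assume this for $j-1$. Then $M^{(j)}$ is flat over $Q_{j-1}$. So $M'=M^{(j)}/(x_i,y_i)_{i<j}$ is Cohen--Macaulay, with support of codimension $j-1$ in $\Spec R_\infty$.

On the support of $M'/(x_j,y_j)$ we have $p=0$, and $\Sigma_i=1$ and $\Phi_i$ unipotent for $i\leq j$. This locus has codimension $j+1$. Hence $x_j,y_j$ is a regular sequence on $M'$. So $M'$ is flat over the regular ring $\Z_p[\zeta][x_j,y_j]/(x_jy_j-\zeta^{-1}+\zeta)$. Reduce modulo $\zeta-1$ and apply the fibrewise criterion of flatness to complete the induction.

Therefore $M=M^{(0)}$ is flat over $Q_d$. It is also flat over the ring $Q=\Z_p[\zeta][\alpha_i^{\pm1},y_i]/(x_iy_i)$, which is \'etale over $Q_d$ at the point considered.

\medskip\noindent{\bf The image of monodromy.}
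On $\cT\otimes M$ we have $\mathcal N=\bigotimes(\Sigma_i-1)$. By flatness, its image is
$$e_1^{\otimes d}\otimes y_1\cdots y_dM\cong M/(x_1,\dots,x_d)M.$$
This is non-zero and $p$-torsion free. On it, $\phi^2$ acts by the constant $\prod\beta_i^2$, which must be the constant $c$ of Proposition \ref{monodromy}.

We claim that this image is the whole kernel of $\phi^2-c$. By flatness it suffices to check this on $Q^{2^d}$. On a component of $\Spec Q$ where some $y_i$ vanishes, no eigenvalue of $\phi^2$ is constant. So the kernel lies in $y_1\cdots y_dQ^{2^d}$. There $\phi^2$ is triangular, with first diagonal entry $c$ and the others of the form $c\ell^{-2n}$, $n>0$. The claim follows.

\medskip\noindent{\bf Conclusion.}
Let the level at $w$ shrink. We check that Proposition \ref{monodromy} passes to the patched module. Put $K_1=\SL_2(\go_w)$, and let $J_1\subset\GL_2(\go_w)$ be the principal congruence subgroup of level $\varpi^n$, $n\geq2$. Let $K_2,J_2$ be their conjugates by $\mathrm{diag}(\varpi,1)$. If $X$ is smooth and $x\in X^{J_1}$ dies in the $\SL_2(F_w)$-coinvariants, then
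$$x=\sum_{i=1,2}\ \sum_{g\in K_i/K_i\cap J_i}(g-1)x_{i,g},\qquad x_{i,g}\in X^{J_i}.$$
To see this, use that $K_1$ and $K_2$ generate $\SL_2(F_w)$, and average over $\langle J_1,J_2\rangle$. That group has pro-order prime to $p$, normalizes both $K_i$, and lies in $K_1J_1$.

An expression of this fixed shape passes to ultralimits. So the map $\mathcal N:\cT\otimes M\to(\cT\otimes M)[\phi^2-c]$ is zero on coinvariants. It is also surjective, so $M/(x_1,\dots,x_d)M$ has no coinvariants. By Nakayama's lemma at each finite level, neither has $M$. Finally, the spherical vectors are a direct summand of $M$, because $\ell+1$ is a unit.
\end{proof}

Let $\cM_S$ be the module of vectors of $\cM$ which are spherical above $\ell_1\ell_2$, localized at the eigenvalues of the $T_\gp$ given by $\gm$. Put $R_S=\widehat\bigotimes_{v\in S}R_v$. At each level, $\cM_S$ is an MCM module over $A\hot R_S$, with $A$ as in Corollary \ref{class}. The ring $A$ includes the unramified lifting rings above $\ell_1\ell_2$. Put $\overline A=A/p$. For $\gr\in\Spec\overline A$, a subscript $\gr$ denotes localization at the prime $(\gr,\gm_{R_S})$.

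\begin{cor}\label{iharacor}
If $\gr$ has height at most three in $\overline A$, then $\cM_{S,\gr}$ has no $\SL_2(F_w)$-coinvariants for any $w\in S$.
\end{cor}

\begin{proof}
Cut $V(\gr)$ by the $2d$ equations $\tr\Phi_v=2$, $v\mid\ell_1\ell_2$. The result has codimension at most $2d+3$. The locus where these equations hold, and where some $\Phi_v$ is trivial above each of $\ell_1$ and $\ell_2$, has codimension $2d+4$. So Proposition \ref{iharaprop} applies to a specialization of $\gr$.
\end{proof}

\section{Local freeness of the Whittaker module.}\label{whit}

Put $\cW=e\cM_S$. Lifts of $\rb$ have bounded conductor at $S$, so $\cW$ is a direct summand of $\cM_S^J$ for a fixed $J$, and is MCM. It is self-dual by (P3), Proposition \ref{tensor} and the Krull--Schmidt theorem. Each component of its support contains a point above $\ga$. There $R_\infty$ is regular, because the local components are generic. By Proposition \ref{classical}(i), \emph{$\cW$ has rank at most one on every component}.

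\subsection{Specializations in characteristic zero.}

\begin{lemma}\label{LG}
Let $z$ be a regular closed point of $\Spec R_S[1/p]$, with residue field $E_z$, and put $\pi_z=\bigotimes_{v\in S}\pi(\rho_{z,v})$. Then $\cM_S\otimes_{R_S}E_z\cong(\cW\otimes_{R_S}E_z)\otimes_{E_z}\pi_z$.
\end{lemma}

\begin{proof}
The Bernstein centre acts on the $\pi(\rho_v)$ by regular functions on $\Spec R_v[1/p]$ \cite{HM}. So it acts on $X=\cM_S\otimes E_z$ by the character of $\pi_z$. The $\SL_2(\go_v)$-invariants of $\cM_S$ are supported where $\Ad\rho_v$ is unramified. A one-dimensional subquotient of $X$ at $v$ would thus force $\rho_{z,v}\cong\chi\oplus\chi\epsilon$, which is a singular point. Hence $eX$ generates $X$.

On each Bernstein component, the endomorphism ring of the Gelfand--Graev representation is the Bernstein centre \cite{BH}. So a non-zero vector of $eX$ generates a representation whose Whittaker space is a line, and this must be $\pi_z$.
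\end{proof}

For $v\in S$, the minimally ramified lifts form a formally smooth component $R_v^{\min}$ of $R_v$ \cite[\S2.4.4]{CHT}. They are the lifts of one inertial type, with zero monodromy if $\rb_v$ is a twist of an unramified representation. By \cite{He} there is a $W[\GL_2(\go_v)]$-lattice $\sigma_v$ such that, for generic $\pi(\rho_v)$, the space $\Hom(\sigma_v,\pi(\rho_v))$ is non-zero exactly when $\rho_v$ is minimal. Its dimension is then constant. Put $\sigma=\bigotimes\sigma_v$ and $\cM^{\min}=\Hom_{K_S}(\sigma,\cM_S)$, where $K_S=\prod_{v\in S}\GL_2(\go_v)$.

\begin{lemma}\label{support}
$\cM^{\min}$ is a non-zero MCM module over $A\hot R_S^{\min}$.
\end{lemma}

\begin{proof}
Only the non-vanishing needs proof; we compare cycles as in \cite{GK}. Patching applies to any $V'$ in place of $V_0$, over the unrestricted rings at $p$, and is exact in $V'$. Take spherical vectors outside $S$, and let $Z(V')$ and $Z^{\min}(V')$ be the cycles of the reductions of $eH_\infty(V')$ and of $\Hom(\sigma,H_\infty(V'))$.

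Let $V'$ be a lattice in a potentially Barsotti--Tate type. As above, the two modules have constant rank on the components containing a modular point (minimal at $S$, for the second), and vanish on the others. By \cite[\S3.1]{Ge}, which rests on \cite{Ki1}, a component at $p$ which contains a modular lift contains one lying on any prescribed components away from $p$. Hence there is a cycle $\mathcal Z(V')$ such that, up to fixed positive factors,
$$Z(V')=\mathcal Z(V')\times[R_S/p],\qquad Z^{\min}(V')=\mathcal Z(V')\times[R_S^{\min}/p].$$

The reductions of these types span the Grothendieck group with given central character. Indeed, the tame types give everything except the Steinberg representations. For $\chi_1/\chi_2$ of conductor $\gp^2$, Brauer characters show that the principal series type reduces to $\mathrm{Ind}(\overline\chi_1\otimes\overline\chi_2)$ plus a class depending only on $\overline\chi_1\overline\chi_2$. Taking first $\overline\chi_1\neq\overline\chi_2$ and then $\overline\chi_1=\overline\chi_2$ gives the Steinberg representations.

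So both formulas hold for $V_0$. By the first assertion of Theorem \ref{localthm}, the two modules are supported on the same local factors at $p$. Since $\cW\neq0$, the lemma follows.
\end{proof}

\subsection{Adjoint Euler factors.}
Choose minimal lifts $\rho_v$ over $W$, for $v\in S$. Put $q=\mathrm Nv$, and define $\eta_v$ according to the shape of $\rho_v$ up to twist:
$$\begin{array}{ll}
\text{(a) unramified, with ratio of eigenvalues }\gamma&\eta_v=(q-1)(q-\gamma)(q-\gamma^{-1}),\\
\text{(b) special}&\eta_v=q^2-1,\\
\text{(c) sum of two characters with ramified ratio}&\eta_v=q-1,\\
\text{(d) irreducible, but reducible on inertia}&\eta_v=q+1,\\
\text{(e) irreducible on inertia}&\eta_v=1.
\end{array}$$
We choose the lifts so that $\eta=\prod\eta_v\neq0$. They define a regular point $z_0:R_S\to W$.

By minimality, the inertia invariants of $\Ad^0\rho_v\otimes W[1/p]/W$ are divisible. Local duality then shows that $\rH^2(G_{F_v},\Ad^0\rho_v)$ has Fitting ideal $(\eta_v)$. This group has the same length as the torsion of the cotangent module of $R_v$ at $\rho_v$.

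Choose $y=(y_1,\dots,y_{3|S|})$ in $\ker z_0$, lifting a basis of the free quotient of the cotangent module. By prime avoidance, we may assume that $(p,y)$ is a system of parameters of $R_S$. Then $R'=R_S/(y)$ is a finite flat complete intersection over $W$, and $R_S^{\min}/(y)=W$. Let $\delta$ generate the annihilator of $\ker z_0$ in $R'$. It spans the socle of $R'/p$. Since the annihilator contains the Fitting ideal,
\begin{equation}\label{upper}
z_0(\delta)\ \text{ divides }\ \eta.
\end{equation}

Realize $\pi_v=\pi(\rho_v)$ in its Kirillov model over $W[1/p]$. The line $e_v\pi_v$ is spanned by the characteristic function $w_v$ of $1+\varpi\go_v$. Let $L_v$ be the $W[\GL_2(F_v)]$-module generated by $w_v$, or equivalently by $C_c^\infty(F_v^\times,W)$. Let $L_v^*$ consist of the vectors with integral Whittaker function, that is, with $e_vgx\in Ww_v$ for all $g$. We have $L_v\subset L_v^*$ \cite[\S3]{EH}. Both lattices are compatible with twisting.

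\begin{lemma}\label{trace}
There are a cyclic $p$-group $\Delta_v\subset\SL_2(\go_v)$ and a $\Delta_v$-equivariant endomorphism $\theta_v$ of $\pi_v$ of finite rank, such that $\theta_v(L_v)\subset L_v^*$ and $\tr\theta_v=|\Delta_v|/\eta_v$ up to a unit.
\end{lemma}

\begin{proof}
In case (e) take $\Delta_v=1$ and $\theta_v=e_v$. Otherwise let $\Delta_v$ be a Sylow subgroup; its order is $q^2-1$ up to a unit. Twist $\pi_v$ to have minimal conductor.

In cases (b), (c) and (d), take the projector onto the invariants of a principal congruence subgroup of level $\varpi^n$. In case (b), with $n=1$, its trace is $q$. In case (c), with $n$ large, it is $(q+1)q^{n-1}$. In case (d), let $2n$ be the conductor exponent. The twists of $\pi_v$ by the characters of $(\go_v/\varpi^n)^\times$ all have this conductor, and each contributes one new vector. So the trace is $(q-1)q^{n-1}$.

In case (a), let $w_0$ and $\widetilde w_0$ be the normalized spherical vectors of $\pi_v$ and of its contragredient. Their Whittaker functions are integral. Pair the two Kirillov models by integration, giving $1+\varpi\go_v$ volume one. Then $\theta_v(x)=\langle x,\widetilde w_0\rangle w_0$ maps $L_v$ to $L_v^*$. By the Rankin--Selberg formula, its trace is
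$$\langle w_0,\widetilde w_0\rangle=\frac{(q-1)(1-q^{-2})}{(1-q^{-1})^2(1-\gamma q^{-1})(1-\gamma^{-1}q^{-1})}.\qedhere$$
\end{proof}

\subsection{Freeness.}

\begin{prop}\label{free}
There is an open set $\mathcal U\subset\Spec\overline A$, with complement of codimension at least three, such that $\cW_\gr$ is free of rank one for $\gr\in\mathcal U$, and $\cW/\gm_{R_S}\cW\cong N/p$ on $\mathcal U$.
\end{prop}

\begin{proof}
Put $X=\cM_S/(y)$ and $\cW'=eX$. The point $z_0$ cuts out a direct summand of $X[1/p]$. Let $X^0$ be the projection of $X$ to it, and $X_0$ the intersection of $X$ with it. Put $\cW^0=eX^0$ and $\cW_0=eX_0$. They have rank one over $A$, by Lemmas \ref{LG} and \ref{support}. Self-duality gives $\cW_0\cong\Hom(\cW^0,\omega_A)$, and multiplication by $\delta$ gives a map $\cW^0\to\cW_0$.

Let $\gr$ have height at most two in $\overline A$. By Corollary \ref{iharacor} and Lemma \ref{kirillov}(ii), $\cW'_\gr$ generates $X_\gr$. So
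\begin{equation}\label{product}
X^0_\gr=\cW^0_\gr\otimes_WL,\qquad L=\textstyle\bigotimes L_v.
\end{equation}

\medskip\noindent{\bf Generic points of $\overline A$.}
Here $A_\gr$ is a discrete valuation ring with uniformizer $p$. Write $\cW_{0,\gr}=p^n\cW^0_\gr$, and identify $\cW^0_\gr$ with $A_\gr$. By (P3) and Corollary \ref{iharacor}, $X_\gr/p$ has no $\SL_2(F_v)$-invariants.

It follows that $p^n\bigotimes L_v^*\subset X_{0,\gr}$. Otherwise, for some $x$ in the left side and some $j\geq1$, the vector $p^jx$ would lie in $X_{0,\gr}$ and be non-zero modulo $p$. It would generate a submodule of $X_\gr/p$ killed by $e$, against Lemma \ref{kirillov}(i).

By \eqref{product}, $p^n\bigotimes\theta_v$ therefore defines an endomorphism $X_\gr\to X^0_\gr\to X_{0,\gr}\subset X_\gr$. It commutes with $\Delta=\prod\Delta_v$. For $J$ small and normal in $K_S$, the module $X_\gr^J$ is free over $A_\gr[\Delta]$, so the trace is divisible by $|\Delta|$. By Lemma \ref{trace}, $\eta$ divides $p^n$. But $p^n$ divides $z_0(\delta)$, which divides $\eta$ by \eqref{upper}. So $\delta:\cW^0\to\cW_0$ is an isomorphism at $\gr$.

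It is also an isomorphism after inverting $p$, hence in codimension one. Thus the reflexive module $\cW_0$ is self-dual. By Corollary \ref{class}, $\cW_0\cong N$.

\medskip\noindent{\bf Primes of height at most two.}
By (P2), $\cM^{\min}/(y)=(X\otimes\sigma^\vee)_{K_S}$. This is MCM over $A$, and $R'$ acts on it through $z_0$. Its surjection onto $(X^0\otimes\sigma^\vee)_{K_S}$ is an isomorphism after inverting $p$, and is therefore an isomorphism. By \eqref{product}, its localization is $\cW^0_\gr\otimes(L\otimes\sigma^\vee)_{K_S}$, which has $\cW^0_\gr$ as a direct summand. So $\cW^0_\gr$ is MCM, and $\delta:\cW^0_\gr\cong\cW_{0,\gr}\cong N_\gr$. This last module is free by Theorem \ref{localthm}(iii).

Let $x$ be a system of parameters of $A_\gr$. The inclusion $\cW_{0,\gr}\subset\cW'_\gr$ is dual to a surjection of MCM modules, so it stays injective modulo $x$. Lifting a generator of $\cW^0_\gr$ gives a map $(A_\gr/x)\otimes R'\to\cW'_\gr/x$. It is injective on the ideal generated by $\delta$, which contains the socle. So it is injective.

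The lengths of its source and target are the multiplicities of $(A\hot R_S)_\gr$ and of $\cW_\gr$ with respect to $(x,y)$. As $\cW$ has rank at most one on each component, the map is bijective. Hence $\cW_\gr$ is free of rank one.

We have shown that $\cW/\gm_{R_S}\cW\to\cW^0/p\to\cW_0/p\cong N/p$ is an isomorphism at $\gr$. This and freeness are open conditions, which gives $\mathcal U$.
\end{proof}

\section{Multiplicities and the type of the Hecke algebra.}

We now prove the Main Theorem. Let $M_\infty$ be the localization of
$$\bigl(\cM_S\otimes_W\Lambda(\xi\circ\det)\bigr)^{K_1(\gn)}$$
at the eigenvalues of the $U_v$ given by $\gm$. It is free over $S_\infty$. Put $M=M_\infty/\ga$. By \eqref{shapiro} and Proposition \ref{tensor},
\begin{equation}\label{copies}
\rH^d(Y,V)_\gm\otimes W\cong M^{2^d}.
\end{equation}

Let $B$ be the image of $R_S\otimes\Lambda[U_v:v\in S]$ in $\End(M_\infty)$. It is local. It is finite over $R_S$, because $U_v$ is killed by a fixed power of the variable times the characteristic polynomial of a Frobenius lift, twisted by $\xi$. Put $\T_\infty=A\hot B$. Its image in $\End(M)$ is $\T_\gm\otimes W$. By (P3), the Atkin--Lehner involution and the Krull--Schmidt theorem, $M_\infty$ is self-dual over $\T_\infty$.

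\begin{lemma}\label{faithful}
$M_\infty$ is a faithful $\T_\infty$-module.
\end{lemma}

\begin{proof}
The ring $R_S$ is reduced, and finite flat over $W[[y]]$. So for a Zariski dense set of $c\in(pW)^{3|S|}$ it is \'etale above the point $y=c$ of the generic fibre. For such $c$, Lemma \ref{LG} gives
$$\bigl(M_\infty/(y-c)\bigr)[1/p]=\bigoplus_z(\cW\otimes E_z)\otimes_{E_z}P_z,$$
where $B$ acts through the finite-dimensional spaces $P_z$. Each $\cW\otimes E_z$ is torsion free over the domain $A\otimes E_z$. Hence the annihilator of $M_\infty/(y-c)$ in $\T_\infty$ is $A\hot I_c$, where $I_c$ is its annihilator in $B$.

As $M_\infty$ is topologically free over $W[[y]]$, we have $\bigcap I_c=0$. As $A$ is topologically free over $W$, we also have $\bigcap A\hot I_c=0$.
\end{proof}

\begin{prop}\label{structure}
The ring $B$ is Gorenstein and $(p,y)$ is a regular sequence in it. With $\overline B=B/(p,y)$, we have $M_\infty/(p,y)\cong(N/p)\otimes_\F\overline B$.
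\end{prop}

\begin{proof}
The Atkin--Lehner involution and the norm map identify the $K_1(\gn)$-invariants above with the $K_1(\gn)$-coinvariants of a twist of $\cM_S\otimes\Lambda$. They carry $U_v$ to its transpose, up to a unit of $\Lambda$. This gives a map $\cW\otimes_{R_S}B\to M_\infty$. By Lemma \ref{kirillov}(ii) and Corollary \ref{iharacor}, it is surjective at each $\gr$ of height at most two. Shrink $\mathcal U$ so that it is surjective on $\mathcal U$.

For $\gr\in\mathcal U$, the module $M_{\infty,\gr}$ is cyclic by Proposition \ref{free} and faithful by Lemma \ref{faithful}. So it is free of rank one over $\T_{\infty,\gr}$. This ring is then Cohen--Macaulay and self-dual, that is, Gorenstein. It is flat and local over $B$, so $B$ is Gorenstein and $(p,y)$ is regular in $B$.

Thus $M_\infty/(p,y)$ restricts to a line bundle on $\mathcal U\times\Spec\overline B$ which deforms $N/p$. As $\overline A$ is Cohen--Macaulay and the complement of $\mathcal U$ has codimension at least three, $\rH^1(\mathcal U,\cO)=0$. So the deformation is trivial. Both modules in the statement are MCM over $\overline A$, so the isomorphism extends from $\mathcal U$.
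\end{proof}

\medskip\noindent{\bf Proof of (i).}
By Proposition \ref{structure} and Theorem \ref{localthm}(iii), the minimal number of generators of $M$ is that of $N$, namely $\prod_C(a(C)+1)$. By self-duality, this is also the dimension of the $\gm$-torsion of the reduction of $M$. Now use \eqref{copies} and the vanishing outside degree $d$.

\medskip\noindent{\bf Proof of (iii).}
The ring $\T_\infty$ is Cohen--Macaulay. It is finite over $S_\infty$ by Lemma \ref{faithful}, hence free. So $\T_\infty/\ga$ is $p$-torsion free. By newform theory, $M[1/p]$ is free of rank one over $\T_\gm\otimes W[1/p]$. At the points of characteristic zero above $\ga$, the module $M_\infty$ is thus cyclic and faithful, hence free. It follows that $\T_\infty/\ga$ acts faithfully on $M$, so that
$$\T_\gm\otimes W=\T_\infty/\ga.$$
The type is unchanged on dividing by a regular sequence, and $B$ is Gorenstein. So the type of $\T_\gm$ is the minimal number of generators of $\omega_A$. This is $\prod_C(2a(C)+1)$ by Theorem \ref{localthm}(iii).

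\medskip\noindent{\bf Proof of (ii).}
The endomorphism ring of $(N/p)\otimes\overline B$ is $\overline A\otimes\overline B$, as one sees on $\mathcal U$. So, modulo $(p,y)$, the self-duality of $M_\infty$ is a unit multiple of the one coming from $N$. Therefore the pairing $M\otimes M\to\omega_{\T_\gm}\otimes W$ reduces modulo $\gm$ to a multiplication of polynomials. In particular, the product of two non-zero classes is non-zero.

Suppose that $M=M'\oplus M''$. Since $M[1/p]$ is free of rank one, the two summands have disjoint supports in characteristic zero, so they pair to zero. One of them must then vanish. Thus $M$ is indecomposable. Each eigenspace of the Weyl group has rank one after inverting $p$, so by \eqref{copies} and the Krull--Schmidt theorem it is isomorphic to $M$. \qed

\medskip
Corollary \ref{equiv} follows, since the faithful module $M$ is free exactly when it is cyclic. For Corollary \ref{congr}, the congruence module of $f$ vanishes exactly when $M$ is the direct sum of its $f$-part and of the complementary part. By (ii), this happens exactly when the latter is zero, that is, when $\T_\gm=\cO$.

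\begin{thebibliography}{99}

\bibitem{BLGGT} T. Barnet-Lamb, T. Gee, D. Geraghty and R. Taylor, \emph{Potential automorphy and change of weight}, Ann. of Math. 179 (2014).

\bibitem{Ba} R. Bartlett, \emph{On the irreducible components of some crystalline deformation rings}, Forum Math. Sigma 8 (2020).

\bibitem{BL} J.-L. Brylinski and J.-P. Labesse, \emph{Cohomologie d'intersection et fonctions $L$ de certaines vari\'et\'es de Shimura}, Ann. Sci. \'Ec. Norm. Sup. 17 (1984).

\bibitem{BH} C. Bushnell and G. Henniart, \emph{Generalized Whittaker models and the Bernstein center}, Amer. J. Math. 125 (2003).

\bibitem{CG} F. Calegari and D. Geraghty, \emph{Modularity lifting beyond the Taylor--Wiles method}, Invent. Math. 211 (2018).

\bibitem{CT} A. Caraiani and M. Tamiozzo, \emph{On the \'etale cohomology of Hilbert modular varieties with torsion coefficients}, Compos. Math. 159 (2023).

\bibitem{CHT} L. Clozel, M. Harris and R. Taylor, \emph{Automorphy for some $l$-adic lifts of automorphic mod $l$ Galois representations}, Publ. Math. IH\'ES 108 (2008).

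\bibitem{D1} F. Diamond, \emph{The Taylor--Wiles construction and multiplicity one}, Invent. Math. 128 (1997).

\bibitem{D2} F. Diamond, \emph{On the Hecke action on the cohomology of Hilbert--Blumenthal surfaces}, Contemp. Math. 210 (1998).

\bibitem{DKS} F. Diamond, P. Kassaei and S. Sasaki, \emph{A mod $p$ Jacquet--Langlands relation and Serre filtration via the geometry of Hilbert modular varieties: splicing and dicing}, arXiv:2001.00530.

\bibitem{Di1} M. Dimitrov, \emph{Galois representations modulo $p$ and cohomology of Hilbert modular varieties}, Ann. Sci. \'Ec. Norm. Sup. 38 (2005).

\bibitem{Di2} M. Dimitrov, \emph{On Ihara's lemma for Hilbert modular varieties}, Compos. Math. 145 (2009).

\bibitem{Ed} B. Edixhoven, \emph{The weight in Serre's conjectures on modular forms}, Invent. Math. 109 (1992).

\bibitem{EH} M. Emerton and D. Helm, \emph{The local Langlands correspondence for $\GL_n$ in families}, Ann. Sci. \'Ec. Norm. Sup. 47 (2014).

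\bibitem{FJ} G. Faltings and B. Jordan, \emph{Crystalline cohomology and $\GL(2,\Q)$}, Israel J. Math. 90 (1995).

\bibitem{Ge} T. Gee, \emph{Automorphic lifts of prescribed types}, Math. Ann. 350 (2011).

\bibitem{GK} T. Gee and M. Kisin, \emph{The Breuil--M\'ezard conjecture for potentially Barsotti--Tate representations}, Forum Math. Pi 2 (2014).

\bibitem{GLS} T. Gee, T. Liu and D. Savitt, \emph{The Buzzard--Diamond--Jarvis conjecture for unitary groups}, J. Amer. Math. Soc. 27 (2014).

\bibitem{SGA2} A. Grothendieck, \emph{Cohomologie locale des faisceaux coh\'erents et th\'eor\`emes de Lefschetz locaux et globaux (SGA 2)}, North-Holland, 1968.

\bibitem{GKKSW} A. Guzman, K. Kansal, I. Kountouridis, B. Savoie and X. Wang, \emph{Smoothness of components of the Emerton--Gee stack for $\GL_2$}, arXiv:2209.09439.

\bibitem{HM} D. Helm and G. Moss, \emph{Converse theorems and the local Langlands correspondence in families}, Invent. Math. 214 (2018).

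\bibitem{He} G. Henniart, \emph{Sur l'unicit\'e des types pour $\GL_2$}, appendix to a paper of C. Breuil and A. M\'ezard, Duke Math. J. 115 (2002).

\bibitem{Il} L. Illusie, \emph{Autour du th\'eor\`eme de monodromie locale}, Ast\'erisque 223 (1994).

\bibitem{IKM} S. Iyengar, C. Khare and J. Manning, \emph{Freeness of Hecke modules at non-minimal levels}, arXiv:2208.13097.

\bibitem{KS} K. Kansal and B. Savoie, \emph{Non-generic components of the Emerton--Gee stack for $\GL_2$}, arXiv:2407.07883.

\bibitem{Ki1} M. Kisin, \emph{Moduli of finite flat group schemes, and modularity}, Ann. of Math. 170 (2009).

\bibitem{Ki2} M. Kisin, \emph{Potentially semi-stable deformation rings}, J. Amer. Math. Soc. 21 (2008).

\bibitem{LS} K.-W. Lan and B. Stroh, \emph{Nearby cycles of automorphic \'etale sheaves}, Compos. Math. 154 (2018).

\bibitem{Mn} J. Manning, \emph{Patching and multiplicity $2^k$ for Shimura curves}, Algebra Number Theory 15 (2021).

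\bibitem{MS} J. Manning and J. Shotton, \emph{Ihara's lemma for Shimura curves over totally real fields via patching}, Math. Ann. 379 (2021).

\bibitem{Ma} B. Mazur, \emph{Modular curves and the Eisenstein ideal}, Publ. Math. IH\'ES 47 (1977).

\bibitem{PR} G. Pappas and M. Rapoport, \emph{$\Phi$-modules and coefficient spaces}, Mosc. Math. J. 9 (2009).

\bibitem{Sc} P. Scholze, \emph{On the $p$-adic cohomology of the Lubin--Tate tower}, Ann. Sci. \'Ec. Norm. Sup. 51 (2018).

\bibitem{Sh} J. Shotton, \emph{The Breuil--M\'ezard conjecture when $l\neq p$}, Duke Math. J. 167 (2018).

\bibitem{TX} Y. Tian and L. Xiao, \emph{On Goren--Oort stratification for quaternionic Shimura varieties}, Compos. Math. 152 (2016).

\bibitem{Wi} G. Wiese, \emph{Multiplicities of Galois representations of weight one}, Algebra Number Theory 1 (2007).

\end{thebibliography}

\end{document}
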